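\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathcal C}
\newcommand{\x}{\mathfrak x}
\newcommand{\y}{\mathfrak y}
\newcommand{\kk}{\mathfrak k}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\mathrm{Lip}}

\title[Exponential mixing and global rigidity]{Exponential mixing and global rigidity of Anosov $\ZZ^k$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

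\begin{document}
\begin{abstract}
Consider a $C^\infty$ action of $\ZZ^2$ on a closed manifold with one transitive Anosov element. We prove that if the action mixes exponentially for the measure of maximal entropy of this element, then it is $C^\infty$ conjugate to an affine action on an infranilmanifold. Nothing is assumed about the topology of the manifold, the hyperbolicity of the other elements, the Lyapunov spectrum or the existence of an invariant volume. This characterizes the affine Anosov $\ZZ^k$-actions without rank-one factors. It reduces the Katok--Spatzier conjecture, for actions with a transitive Anosov element, to a statement about decay of correlations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a closed connected manifold. A diffeomorphism $f$ of $M$ is Anosov when $TM$ is the sum of two continuous invariant bundles $E^s$ and $E^u$, uniformly contracted by $Df$ and by $Df^{-1}$ respectively. Every known example is topologically conjugate to an affine map of an infranilmanifold, usually by a non-differentiable conjugacy. A smooth $\ZZ^k$-action is Anosov when at least one of its elements is. For $k\ge2$, the conjecture of Katok and Spatzier predicts that such an action is \emph{smoothly} conjugate to an affine one unless it has a rank-one factor.

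On infranilmanifolds there is a linear model to compare with. When this model has no rank-one factor, smooth rigidity was proved by Rodriguez Hertz and Wang \cite{RHW14}, after \cite{KS97,FKS13}. On a general manifold the model has to be constructed. This was done in \cite{KSa06,KSp07,DX20,SV24} under two kinds of assumptions. First, the action must have many Anosov elements, for instance a projectively dense set. Second, the coarse Lyapunov spaces must be one-dimensional, quasiconformal or pinched. The first assumption is a serious one: Vinhage's counterexamples to the $\RR^k$ version of the conjecture \cite{Vin25} have Anosov elements, but not a dense set of them. For volume-preserving actions of higher rank lattices, where cocycle superrigidity is available, Lee and Maldonado \cite{LM26} recently showed that one Anosov element suffices.

Damjanovi\'c and Zhang \cite{DZ26} study the border between the two classes in the conjecture from the side of the actions that have rank-one factors. We approach it from the other side. A rank-one factor prevents correlations from decaying along a subgroup of corank one. In contrast, an affine Anosov action without rank-one factors contains a copy of $\ZZ^2$ along which all correlations decay exponentially \cite{GS15}. This decay is the analytic input in \cite{FKS13,RHW14}, which suggests the following.

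\begin{question}\label{q1}
Is an exponentially mixing Anosov $\ZZ^2$-action on an arbitrary closed manifold necessarily affine?
\end{question}

Our main result, Theorem~\ref{A}, says that it is, when mixing refers to the measure of maximal entropy or to any invariant Gibbs measure. Both kinds of assumptions above disappear. One Anosov element is enough, and multiple exponents, resonances, Jordan blocks and negatively proportional exponents are all allowed.

With one Anosov element the Lyapunov subspaces are only measurable, so most of the proof takes place almost everywhere. The key step, Proposition~\ref{prop:mix}, uses mixing to show that a measurable structure which is invariant along the stable manifolds of one direction in $\RR^2$ is invariant along both Anosov foliations. It follows that the Lyapunov splitting is homogeneous along almost every stable and unstable leaf. Hence the \emph{continuous} splitting $E^s\oplus E^u$ is smooth along almost every leaf, and a linear estimate makes it smooth everywhere. The holonomies then turn out to be polynomial. This gives a smooth invariant connection and, as in \cite{KSa06,DX20}, we conclude with a theorem of Benoist and Labourie \cite{BL93}.

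We do not prove the Katok--Spatzier conjecture itself, since we do not derive mixing from the absence of rank-one factors. Section~\ref{sec:open} states what remains. An application to centralizers is given in Section~\ref{sec:app}.

\section{Formulation of the results}
All actions are $C^\infty$. As in \cite{DZ26}, a \emph{rank-one factor} of a $\ZZ^k$-action is a smooth equivariant submersion onto a manifold of positive dimension on which the group acts through a homomorphism to $\ZZ$. One may first pass to a finite cover and to a subgroup of finite index.

\begin{definition}[Exponential mixing]
An action $\alpha:\ZZ^2\curvearrowright M$ is \emph{exponentially mixing} for an invariant probability measure $\mu$ if there are $C,\eta>0$ such that
\begin{equation}\label{eq:EM}
\Bigl|\int\varphi\cdot\psi\circ\alpha(b)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Bigr|\le Ce^{-\eta|b|}\|\varphi\|_{\Lip}\|\psi\|_{\Lip}
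\end{equation}
for all $b\in\ZZ^2$ and all Lipschitz functions $\varphi,\psi$.
\end{definition}
By mollification, H\"older norms or $C^l$ norms give the same notion.

\subsection{Exponentially mixing actions}
\begin{mainthm}\label{A}
Let $\alpha:\ZZ^2\curvearrowright M$ be an action containing a transitive Anosov diffeomorphism $f$. Let $\mu$ be an $\alpha$-invariant measure which is the equilibrium state of $f$ for a H\"older potential. If $\alpha$ is exponentially mixing for $\mu$, then $\alpha$ is $C^\infty$ conjugate to an affine action on an infranilmanifold.
\end{mainthm}

The measure of maximal entropy of $f$ is unique, hence $\alpha$-invariant, so it is always an admissible choice of $\mu$. So is an invariant volume, and in that case transitivity is automatic.

\subsection{A characterization of the affine actions}
\begin{mainthm}\label{B}
For an Anosov action $\alpha:\ZZ^k\curvearrowright M$ the following are equivalent.
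\begin{enumerate}[\rm(i)]
\item $\alpha$ has no rank-one factor and is $C^\infty$ conjugate to an affine action on an infranilmanifold.
\item Some subgroup isomorphic to $\ZZ^2$ contains a transitive Anosov element and is exponentially mixing for the measure of maximal entropy of that element.
\end{enumerate}
\end{mainthm}

\subsection{What is left of the conjecture}\label{sec:open}
Uniformity in the direction of $b$ is essential in \eqref{eq:EM}. In the product action of two transitive Anosov diffeomorphisms, each element off the two axes mixes exponentially, yet the action need not be affine. By Theorem~\ref{B}, the Katok--Spatzier conjecture for actions with a transitive Anosov element is equivalent to a positive answer to the next question.

\begin{question}
If such an action has no rank-one factor, does it satisfy condition (ii) of Theorem~\ref{B}?
\end{question}

\section{Preliminaries}
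Until the proof of Theorem~\ref{A} is complete we work under its hypotheses. We write $f=\alpha(a_0)$ and $bx=\alpha(b)x$. The topological entropy of $f$ is $h$, and its foliations are $W^s$ and $W^u$. The aim is to verify the hypotheses of the following theorem.

\begin{theorem}[\cite{BL93}]\label{thm:BL}
A transitive $C^\infty$ Anosov diffeomorphism which has $C^\infty$ stable and unstable bundles and preserves a $C^\infty$ linear connection is $C^\infty$ conjugate to a hyperbolic affine map of an infranilmanifold.
\end{theorem}

\subsection{Invariant volume}
The first lemma is the higher rank trick of \cite{KS94}. For the facts about equilibrium states used here, see \cite{Bow75,PP90}.

\begin{lemma}\label{lem:vol}
The measure $\mu$ is the measure of maximal entropy of $f$, and it has a continuous positive density. There is a positive H\"older volume density $\omega$ on $E^u$ which $f$ multiplies by a constant.
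\end{lemma}
\begin{proof}
Let $g=\alpha(b)$ with $b$ independent of $a_0$. Let $\varphi$ be a H\"older function of mean zero such that $\varphi\circ g-\varphi$ is a H\"older coboundary for $f$. By telescoping, for every $j$ the asymptotic variance of $\varphi$ equals
\[
\sum_{n\in\ZZ}\int\varphi\cdot\varphi\circ f^n\,d\mu=\sum_{n\in\ZZ}\int\varphi\cdot\varphi\circ f^ng^j\,d\mu .
\]
By \eqref{eq:EM} the right side tends to $0$ as $j\to\infty$. So the variance vanishes and $\varphi$ is a H\"older coboundary.

After subtracting the mean, this applies to $\log|\det Df|$ and $\log|\det Df|_{E^u}|$ by the chain rule. It applies to the potential of $\mu$ because $g_*\mu=\mu$. All three functions are therefore cohomologous to constants. The first gives a continuous positive density which $f$ multiplies by a constant, necessarily $1$. The second gives $\omega$, and shows that this invariant volume, being the SRB measure, has maximal entropy. The third shows that $\mu$ has maximal entropy.
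\end{proof}

\subsection{Regular frames}
Let $\Sigma\subset(\RR^2)^*$ be the set of Lyapunov exponents of $\mu$, with Oseledets spaces $E_\chi$. No exponent vanishes on $a_0$. Fix a vector space $T=\bigoplus_{\chi\in\Sigma}T_\chi$ with $\dim T_\chi=\dim E_\chi$, and let $\theta_b$ act on $T_\chi$ by $e^{\chi(b)}$. Consider a monomial map or vector field with values in $T_\chi$, whose factors are coordinates of $T_{\chi_1},\dots,T_{\chi_p}$. Its \emph{weight} is $w=\chi-\chi_1-\dots-\chi_p$. Conjugation by $\theta_b$ multiplies it by $e^{w(b)}$.

We use three integers $1\le q\ll r\ll N$. The integer $q$ will depend only on $\Sigma$ and $\dim M$. The integer $r$ is any sufficiently large one, and $N$ is large in terms of $q$, $r$ and the action.

A \emph{frame} at $x$ is the $N$-jet at $0$ of a local diffeomorphism $(T,0)\to(M,x)$. Frames are compared in a fixed finite atlas. We write $|\phi|$ for the norm of the jet $\phi$ plus the norm of the inverse of its linear part. Put
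\[
b\phi=\alpha(b)\circ\phi\circ\theta_b^{-1},
\]
and call $\phi$ \emph{regular} if $\log|b\phi|=o(|b|)$ as $|b|\to\infty$. The linear part of a regular frame sends $T_\chi$ to $E_\chi$. Let $K$ be the group of $N$-jets of diffeomorphisms of $(T,0)$ commuting with every $\theta_b$. Measurable coordinate germs of a similar kind are used for lattice actions in \cite{RHW26}.

A \emph{sector} is a convex cone $I\subset(\RR^2)^*$ which is spanned by elements of $\Sigma$ and contains no line. A \emph{ray} is a one-dimensional sector. Put
\[
T_I=\bigoplus_{\chi\in I}T_\chi,\qquad \C_I=\{b\in\RR^2:\chi(b)<0\text{ for all }\chi\in\Sigma\cap I\}.
\]
For $b\in\RR^2\setminus\{0\}$, let $I(b)$ be the sector, possibly $\{0\}$, spanned by the exponents that are negative on $b$. We call $I(a)$ \emph{full} if $a\in\ZZ^2$ and no exponent vanishes on $a$. Every sector lies in a full one. We write $I^-=I(a_0)$ and $I^+=I(-a_0)$, and abbreviate the indices $I^\pm$ to $\pm$. Thus $T_-$ corresponds to $E^s$ and $T_+$ to $E^u$.

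Two points, or two frames, are \emph{$I$-asymptotic} if the distance between their images under $b$ decays exponentially in $|b|$ on each closed cone contained in $\C_I\cup\{0\}$.

\begin{lemma}\label{lem:frames}
\begin{enumerate}[\rm(1)]
\item Almost every point $x$ carries regular frames. They form one orbit of $K$, and there is a measurable choice $\bar\phi(x)$ of one of them.
\item Let $x,y$ be $I$-asymptotic points carrying regular frames. Each regular frame at $x$ is $I$-asymptotic to exactly one regular frame at $y$.
\end{enumerate}
\end{lemma}
We call the frame in (2) the \emph{transport} of the given one. It does not change when $I$ is enlarged. It is a version for jets of the measurable connection in \cite{EM18}.

\begin{proof}
(1) Apply the higher rank Oseledets theorem \cite[Theorem~2.4]{BRHW23}, whose errors are $o(|b|)$ uniformly in the direction of $b$, to the cocycle $\xi\mapsto\xi\circ\alpha(-b)$ on $N$-jets of functions vanishing at the base point. Its Oseledets space with exponent $-\chi$ projects onto $E_\chi^*$. Lifting bases of the spaces $E_\chi^*$ gives a jet $\xi:(M,x)\to(T,0)$ for which the norm and the Jacobian of $\theta_b\circ\xi\circ\alpha(-b)$ are $e^{o(|b|)}$. Thus $\xi^{-1}$ is regular. If $\phi,\psi$ are regular at $x$, then $\theta_b\phi^{-1}\psi\theta_b^{-1}$ grows subexponentially in all directions, so $\phi^{-1}\psi\in K$.

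(2) Let $\phi,\psi$ be any regular frames at $x,y$. When $bx$ and $by$ are close, let $\iota$ be the translation in a chart that takes $by$ to $bx$, and put $\kappa_b=(b\phi)^{-1}\circ\iota\circ(b\psi)$. For bounded $e\in\ZZ^2$ the chain rule gives
\begin{equation}\label{eq:rec}
\kappa_{b+e}=\theta_e\kappa_b\theta_e^{-1}+O\bigl(d(bx,by)\,|b\phi|^C|b\psi|^C\bigr).
\end{equation}
On closed subcones of $\C_I\cup\{0\}$ the error is exponentially small, and $\kappa_b^{\pm1}$ has size $e^{o(|b|)}$. The coefficients of weight zero therefore converge exponentially fast. For a coefficient of weight $w\ne0$, choose $e$ with $w(e)>0$ and apply \eqref{eq:rec} along $b,b+e,\dots,b+\lfloor\delta|b|\rfloor e$ with $\delta$ small. This shows that the coefficient is exponentially small. Hence $\kappa_b$ converges exponentially to a jet $\kappa$ of weight zero, which is invertible because $\kappa_b^{-1}$ is subexponential. The transport of $\phi$ is $\psi\kappa^{-1}$. For uniqueness, $\psi$ and $\psi\kappa'$ with $\kappa'\in K$ can be asymptotic only if $\kappa'=\id$.
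\end{proof}

\subsection{Charts along leaves}
We need nonuniform normal forms on leaves, as in \cite{KSa17,Mel19}, together with $q$ transverse derivatives. We obtain them by the usual limit of the parameterization method \cite{CFL03}.

A \emph{$q$-jet along $T_I$} is the family of $q$-jets, at the points $v\in T_I$, of a local diffeomorphism defined near $T_I$ in $T$. Its $C^r$ norm is that of this family as a function of $v$. We use the same symbol for the underlying map on $T_I$.

\begin{lemma}\label{lem:charts}
To each sector $I$ and each regular frame $\phi$ at $x$ one can assign a $q$-jet $\phi^I$ along $T_I$, of class $C^r$ and with values in $M$, such that:
\begin{enumerate}[\rm(1)]
\item at $v=0$, the jet $\phi^I$ and its first $r$ derivatives in $v$ are those given by $\phi$;
\item $(b\phi)^I=\alpha(b)\circ\phi^I\circ\theta_b^{-1}$, and $(\phi\kappa)^I=\phi^I\circ\kappa$ for $\kappa\in K$;
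\item for each $\epsilon>0$ and all large $|b|$, on the ball of radius $e^{-\epsilon|b|}$, the $C^r$ norm of $(b\phi)^I$, the norms of the inverse jets and the bi-Lipschitz constant are at most $e^{\epsilon|b|}$;
\item $\phi^I$ restricts to $\phi^J$ when $J\subset I$.
\end{enumerate}
The bounds in {\rm(3)} are uniform over uniformly regular families of frames. The map $\phi^I:T_I\to M$ is an injective immersion, and its image $W^I(x)$ consists of points $I$-asymptotic to $x$. If $I=I(a)$ is full, then for almost every $x$ this image is the Pesin stable manifold of $\alpha(a)$.
\end{lemma}
\begin{proof}
Fix $a\in\C_I\cap\ZZ^2$, so that $\|\theta_{na}|_{T_I}\|\le e^{-cn}$. Represent $b\phi$ by $\Phi_b=\exp_{bx}\circ P_b$, where $P_b$ is a polynomial of degree at most $N$, and set
\[
F_n=\alpha(-na)\circ\Phi_{na}\circ\theta_{na}.
\]
We get $F_{n+1}$ from $F_n$ by replacing $\Phi_{na}$ with $\alpha(-a)\Phi_{(n+1)a}\theta_a$. These two maps have the same $N$-jet at $0$, and their derivatives are $e^{o(n)}$ on a ball of radius $e^{-o(n)}$. For $v$ in a compact part of $T_I$, their $(q+r)$-jets at $\theta_{na}v$ thus differ by at most $e^{-c(N+1-q-r)n+o(n)}$. Composition with $\alpha(-na)$ and $\theta_{na}$ multiplies this by at most $L^n$, where $L$ depends on $q+r$ but not on $N$. So the $(q+r)$-jets of $F_n$ converge along $T_I$. This defines $\phi^I$ and gives (1).

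The same estimate shows that the limit is unchanged if the $\Phi_{na}$ are replaced by other representatives with subexponential bounds, which gives (2). Summing the series for $b\phi$, with $\log|(b+na)\phi|=o(|b|+n)$, gives the $C^r$ bound in (3). The other two bounds follow from (1) and the $C^r$ bound for a smaller $\epsilon$.

Properties (1)--(3) determine $\phi^I$. Indeed, two candidates for $(na\phi)^I$ differ at $\theta_{na}v$ by $e^{-crn+o(n)}$, and going back to time $0$ costs an exponential factor independent of $r$. This gives (4).

By (2) and (3), $\phi^I$ is an injective immersion, its jets are invertible, and its image consists of points $I$-asymptotic to $x$. If $I=I(a)$ is full, the image lies in the Pesin stable manifold and has the same dimension. Its $n$-th iterate contains the ball of radius $e^{-2\epsilon n}$ about $nax$ in the leaf, for large $n$. Hence it is the whole stable manifold.
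\end{proof}

From now on all points lie in an invariant conull set where the two lemmas apply, and all frames are regular.

For sectors $J\subset I$, let $\U_I^J$ be the set of $q$-jets along $T_I$ of maps $T\to T$ that preserve $T_I$ and have the form
\[
\id+(\text{a sum of monomials with weights in }J\setminus\{0\}).
\]
The degree in the transverse variables is at most $q$, and this bounds the degree in the variables of $T_I$ in terms of $q$ and $\Sigma$. Weights add under composition. So $\U_I^J$ is a finite-dimensional unipotent algebraic group, and $K$ acts on it by conjugation.

\begin{lemma}\label{lem:trans}
Let $J\subset I$, let $y\in W^J(x)$, and let $\psi$ be the transport to $y$ of a frame $\phi$ at $x$. Then $\psi^I=\phi^I\circ\tau$ with $\tau\in\U_I^J$.
\end{lemma}
\begin{proof}
We may assume that $I=I(a)$ is full, since a map with weights in $J$ preserves $T_{I'}$ whenever $J\subset I'\subset I$. Then $W^I(x)=W^I(y)$, so $\tau=(\phi^I)^{-1}\psi^I$ is defined. The transition between the charts of $b\phi$ and $b\psi$ is $\tau_b=\theta_b\tau\theta_b^{-1}$.

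For $b=na$ the point $\tau_b(0)$ is exponentially small. By Lemma~\ref{lem:charts}(3), $\tau_b$ has $C^r$ norm at most $e^{C\epsilon n}$ on the ball of radius $e^{-C\epsilon n}$. So at any point the $r$-th derivatives of $\tau$ along $T_I$ are at most
\[
e^{C\epsilon n}\,\|\theta_{-na}\|\,\|\theta_{na}\|^q\,\|\theta_{na}|_{T_I}\|^r,
\]
which tends to $0$. Thus $\tau$ is polynomial of degree less than $r$ along $T_I$.

Now let $b\to\infty$ along a rational half-line in $\C_J$. Then $\tau_b(0)$ is exponentially small and $b\phi$, $b\psi$ are exponentially close. By (1) and (3) of Lemma~\ref{lem:charts}, all coefficients of $\tau_b-\id$ tend to $0$. So each weight of $\tau-\id$ is negative on $\C_J\cap\ZZ^2$, that is, it lies in $J\setminus\{0\}$.
\end{proof}

Let $R$ be a boundary ray of $I$, and let $I'$ be spanned by the other exponents in $I$. Evaluate weights at a vector on which $R$ vanishes and the exponents of $I'$ are negative. We see that elements of $\U_I^I$ permute the cosets of $T_{I'}$ in $T_I$, and that elements of $\U_I^{I'}$ preserve each coset. Therefore
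\begin{equation}\label{eq:coset}
W^{I'}(y)=\phi^I(v+T_{I'})\qquad\text{for }y=\phi^I(v).
\end{equation}

\begin{lemma}\label{lem:ac}
Let $I$ be a sector. A measurable set is conull if and only if it is conull in $W^I(x)$, for leaf volume, for almost every $x$.
\end{lemma}
\begin{proof}
For full sectors this holds because the conditional measures of volume on Pesin stable manifolds are equivalent to leaf volume; see \cite{BP07} and \cite[Corollary~6.1.4]{LY85}. It passes from $I$ to $I'$ as follows. By \eqref{eq:coset} and Fubini's theorem, a set $E$ is conull in $W^I(x)$ exactly when $\{y:E\text{ is conull in }W^{I'}(y)\}$ is. Every sector is obtained from a full one by removing boundary rays.
\end{proof}

By iterating this lemma, every conull set contains an invariant conull set $M_0$ which is conull in $W^I(x)$ for every $x\in M_0$ and every $I$. We work over such a set and shrink it when necessary.

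\section{Proofs}
\subsection{An invariance principle}
Let $K$ act continuously on a Polish space, and let $\Xi$ be a measurable map from frames over $M_0$ to this space. We call $\Xi$ \emph{equivariant} if
\[
\Xi(\phi\kappa)=\kappa^{-1}\cdot\Xi(\phi),\qquad \Xi(b\phi)=\theta_b\cdot\Xi(\phi).
\]
We call it \emph{$I$-invariant} if it is unchanged by transport along $W^I$ between points of some conull set. It is enough to check this for almost every $x$ and almost every point of $W^I(x)$, because two such points $x$ on one leaf can be compared with a common third point.

\begin{proposition}\label{prop:mix}
If $\Xi$ is equivariant and $I(b_*)$-invariant for some $b_*\in\RR^2\setminus\{0\}$, then $\Xi$ is $I^+$-invariant and $I^-$-invariant.
\end{proposition}

Step 1 below is a weak form of the equidistribution of leaves obtained from mixing in \cite{DKRH24}. Step 2 is in the spirit of the local entropy averages of \cite{HS12}.

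\begin{proof}
We treat $I^+$. For $I^-$, replace $f$ by $f^{-1}$. Write $I=I(b_*)$ with $|b_*|=1$. Choose $b_n\in\ZZ^2$ within bounded distance of $-nb_*$, with $b_0=0$. Put
\[
\rho=e^{-\beta n},\qquad m=\lfloor\beta'n\rfloor,\qquad \lambda=-\sum_{\chi\in I}\chi(b_*)\dim T_\chi,
\]
where $\beta=\eta/(\dim M+3)$ and $\beta'>0$ is so small that $\Lip(f)^m\rho\to0$.

Fix $\varepsilon>0$. Choose a compact set $\Lambda\subset M_0$ with $\mu(\Lambda)>1-\varepsilon$ on which $\bar\phi$ and $\Xi\circ\bar\phi$ are continuous and the frames $\bar\phi$ are uniformly regular. Consider the orbit segments $(f^jb_ny)_{0\le j<m}$. Their empirical measures converge to $\mu$, and their frequencies of visits to $\Lambda$ converge to $\mu(\Lambda)$, in probability with respect to $y$. We restrict $n$ to a subsequence along which both converge almost everywhere.

By Lemma~\ref{lem:ac} and Egorov's theorem we can find $x\in M_0$, a compact disc $D\subset W^I(x)$ and a set $A\subset D\cap M_0$ of positive leaf volume with two properties. The above convergences are uniform on $A$, and the transports $\psi_y$ of $\bar\phi(x)$ to the points $y\in A$ are uniformly regular. (If $T_I=0$, take $A=\{x\}$.) For each $n$, the map $\Xi$ is constant on the frames $b_n\psi_y$, $y\in A$.

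\medskip\noindent\emph{Step 1: the set $b_nA$ is almost dense at scale $\rho$.} Write $B(E,\rho)$ for the $\rho$-neighborhood of $E$. We claim that
\begin{equation}\label{eq:dense}
\mu\bigl(B(b_nA,2\rho)\bigr)\ge e^{-o(n)}.
\end{equation}
Let $B_n(y,\rho)$ be the set of $z$ with $d(b_jy,b_jz)<\rho$ for $0\le j\le n$. Fix a small $\delta>0$ and let $y\in A$.

Let $\Psi_j$ represent $b_j\psi_y$ as in the proof of Lemma~\ref{lem:charts}. Suppose $v\in T$ and $|v|,|\theta_{b_n}v|\le\rho e^{-\delta n}$. Then $|\theta_{b_j}v|\le C\rho e^{-\delta n}$ for all $j\le n$. Taylor's formula, applied at each step, gives
\[
d\bigl(b_j\Psi_0(v),\Psi_j(\theta_{b_j}v)\bigr)\le L^ne^{o(n)}\rho^{N+1},
\]
where $L$ depends only on the action. Since $N$ is large, $\Psi_0(v)\in B_n(y,\rho)$ for large $n$. Hence
\[
\mu(B_n(y,\rho))\ge\rho^{\dim M}e^{-\lambda n-C\delta n}.
\]

Next let $\psi_y^I(v)\in D\cap B_n(y,2\rho)$. Then $|v|\le C\rho$. Moreover $|\theta_{b_j}v|\le\rho e^{\delta n}$ for all $j\le n$, by induction: this bound puts $\theta_{b_{j+1}}v$ in the ball where Lemma~\ref{lem:charts}(3) applies. So $D\cap B_n(y,2\rho)$ has leaf volume at most $\rho^{\dim T_I}e^{-\lambda n+C\delta n}$.

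Take a maximal family of points $y\in A$ none of which lies in the set $B_n(y',2\rho)$ of another. These sets cover $A$, and the sets $B_n(y,\rho)$ are disjoint. By the two estimates, the union $S$ of the latter satisfies
\[
\mu(S)\ge\rho^{\dim M-\dim T_I}e^{-C\delta n}.
\]
On the other hand $S\subset B(D,\rho)$ and $b_nS\subset B(b_nA,\rho)$. Applying \eqref{eq:EM} to cutoff functions with Lipschitz constant $1/\rho$ gives
\[
\mu(S)\le C\rho^{\dim M-\dim T_I}\mu\bigl(B(b_nA,2\rho)\bigr)+C\rho^{\dim M+1}.
\]
As $\delta$ is arbitrary, \eqref{eq:dense} follows.

\medskip\noindent\emph{Step 2: pairs that equidistribute on unstable plaques.} Fix a Markov partition for $f$ of small diameter. We may assume that $M_0$ misses its boundary. By Lemma~\ref{lem:vol}, $\mu$ is a Markov measure and the cylinders of length $m$ have measure comparable to $e^{-hm}$. The $2\rho$-neighborhood of such a cylinder lies in a Bowen ball for $f$ of length $m$ and small radius, so it has measure at most $Ce^{-hm}$. By \eqref{eq:dense}, $b_nA$ meets $e^{hm-o(n)}$ cylinders.

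The frames $b_n\psi_y$ have size $e^{o(n)}$. Let $\delta_n\to0$ so slowly that $\delta_nn$ dominates $\log n$ and all the terms $o(n)$ coming from uniform regularity. Divide these frames into at most $e^{C\delta_nn}$ classes of diameter $e^{-\delta_nn}$. One class contains a set $E_n$ of $e^{hm-o(m)}$ frames lying over distinct cylinders. The uniform measure on $E_n$ induces a law on words of length $m$ whose relative entropy with respect to $\mu$ is $o(m)$.

Choose $j\in[0,m)$ uniformly. Choose $\psi,\psi'\in E_n$, each uniformly distributed, with the same symbols at times $0,\dots,j$ and conditionally independent given these symbols. Let $z,z'$ be the images of their base points under $f^j$. The law of $z$ tends to $\mu$ by the choice of $A$. Fix $l$, and consider the conditional law of the next $l$ symbols given those up to time $j$. By the chain rule for relative entropy and Pinsker's inequality, its mean distance in total variation from the Markov law tends to $0$.

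Hence the law of $(z,z')$ converges weakly to the relatively independent product $\mu^{(2)}$ of $\mu$ with itself over the partition into unstable Markov plaques. For large $n$, with probability at least $1-5\varepsilon$, we have $z,z'\in\Lambda$ and $j\ge\varepsilon m$. So the set of limit points of such pairs, as $n\to\infty$, has $\mu^{(2)}$-measure at least $1-5\varepsilon$.

\medskip\noindent\emph{Step 3: passing to the limit.} Let $(z_\infty,z_\infty')$ be such a limit point, reached along a subsequence. Write $(ja_0)\psi=\bar\phi(z)\kappa$ and $(ja_0)\psi'=\bar\phi(z')\kappa'$. The elements $\kappa,\kappa'\in K$ and their inverses have size $e^{o(n)}$. With $\zeta=\kappa\kappa'^{-1}$, the equality $\Xi(\psi)=\Xi(\psi')$ becomes
\begin{equation}\label{eq:same}
\Xi(\bar\phi(z))=\Xi(\bar\phi(z')\zeta^{-1}).
\end{equation}
Let $\kappa_i$ be the jet in \eqref{eq:rec} for the frames $\bar\phi(z),\bar\phi(z')$ at time $-ia_0$, and let $\kappa_i^0$ be its part of weight zero. Since $\psi$ and $\psi'$ are $e^{-\delta_nn}$-close, $\kappa_j-\zeta\to0$. Since their base points also share the symbols up to time $j$, the local product structure gives
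\[
d(f^{-i}z,f^{-i}z')\le C(e^{-ci}+e^{-\delta_nn}),\qquad0\le i\le j.
\]
Sum \eqref{eq:rec} from $i$ to $j$, using uniform regularity on $\Lambda$. This gives $|\kappa_i^0-\zeta|\le Ce^{-ci/2}+o(1)$ as $n\to\infty$.

Let first $n\to\infty$ and then $i\to\infty$. We find that $z'_\infty\in W^u(z_\infty)$, and that $\zeta$ converges to the element of $K$ constructed in the proof of Lemma~\ref{lem:frames}(2) for $\bar\phi(z_\infty)$ and $\bar\phi(z'_\infty)$. Thus $\bar\phi(z')\zeta^{-1}$ converges to the transport of $\bar\phi(z_\infty)$. By \eqref{eq:same} and continuity on $\Lambda$, the transport from $z_\infty$ to $z'_\infty$ preserves $\Xi$.

Since $\varepsilon$ is arbitrary, this holds for $\mu^{(2)}$-almost every pair. By equivariance it extends from plaques to whole unstable leaves.
\end{proof}

\subsection{Homogeneity of stable and unstable leaves}
Let $I$ be $I^+$ or $I^-$. For a sector $J\subset I$, a frame $\phi$ over $M_0$ and almost every $v\in T_J$, let $\sigma_\phi^J(v)\in\U_I^J$ be the transition of Lemma~\ref{lem:trans} from $\phi$ to its transport at $\phi^J(v)$. It sends $0$ to $v$. We regard $\sigma_\phi^J$ as a point in the Polish space of measurable maps $T_J\to\U_I^J$, with local convergence in measure. The group $K$ acts continuously on this space by $(\kappa\cdot\sigma)(\kappa v)=\kappa\sigma(v)\kappa^{-1}$, and $\phi\mapsto\sigma^J_\phi$ is equivariant.

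\begin{lemma}\label{lem:wall}
Let $R\subset I$ be a ray, and let $b_*\ne0$ be a vector on which $R$ vanishes. Then $\sigma^R$ is $I(b_*)$-invariant.
\end{lemma}
\begin{proof}
Let $J'=I(b_*)$, and let $J$ be the sector spanned by $R$ and $J'$. Let $\phi'$ be a transport of $\phi$ along $W^{J'}$. For almost every $v\in T_R$, the points $y=\phi^R(v)$ and $y'=\phi'^R(v)$ lie in $M_0$. The transition from $\phi^J$ to $\phi'^J$ lies in $\U_J^{J'}$, so it preserves $v+T_{J'}$. By \eqref{eq:coset}, $y'\in W^{J'}(y)$. Let $\psi,\psi'$ be the transports of $\phi,\phi'$ to $y,y'$. They are $J$-asymptotic, hence $J'$-asymptotic by uniqueness of transport.

So there are $c>0$ and an open cone around $b_*$ on which both pairs $(b\phi,b\phi')$ and $(b\psi,b\psi')$ are eventually $e^{-c|b|}$-close. Given a small $\epsilon>0$, let $b\to\infty$ along a rational half-line in this cone on which the largest of the numbers $\chi(b)$, $\chi\in\Sigma\cap R$, lies between $-2\epsilon|b|$ and $-\epsilon|b|$.

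Put $\tau=\sigma^R_\phi(v)$ and $\tau'=\sigma^R_{\phi'}(v)$, and let $\tau_b,\tau_b'$ be their conjugates by $\theta_b$. These stay bounded, send $0$ to the same point $\theta_bv=O(e^{-\epsilon|b|})$, and satisfy
\[
(b\psi)^I=(b\phi)^I\circ\tau_b,\qquad(b\psi')^I=(b\phi')^I\circ\tau_b'.
\]
Let $p$ bound the degrees of the elements of $\U_I^R$ along $T_I$. By Lemma~\ref{lem:charts} and Taylor's formula, the derivatives of order at most $p$ of $(b\phi)^I$ and $(b\phi')^I$ at $\theta_bv$ differ by at most
\[
e^{o(|b|)}\bigl(e^{-c|b|}+e^{-(r-p)\epsilon|b|}\bigr).
\]
The same holds for $(b\psi)^I$ and $(b\psi')^I$ at $0$, and hence for the coefficients of $\tau_b$ and $\tau_b'$. The weights $w$ occurring in $\U_I^R$ lie in $R$, so $|w(b)|\le C_0\epsilon|b|$, where $C_0$ depends only on $q$ and $\Sigma$. Therefore
\[
|\tau-\tau'|\le e^{C_0\epsilon|b|+o(|b|)}\bigl(e^{-c|b|}+e^{-(r-p)\epsilon|b|}\bigr).
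\]
Taking $r>p+C_0$ and $\epsilon<c/C_0$, we get $\tau=\tau'$.
\end{proof}

The next statement replaces the transitive groups of isometries of leaves constructed in \cite{KS97}.

\begin{proposition}\label{prop:groups}
After shrinking $M_0$, each frame $\phi$ over $M_0$ determines closed connected subgroups $U^\pm\subset\U_\pm^\pm$ acting simply transitively on $T_\pm$. They contain the transitions from $\phi$ to all its transports over $M_0$ along $W^u$, respectively $W^s$. They depend measurably and equivariantly on $\phi$, and are unchanged by transport along $W^s$ and $W^u$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:wall} and Proposition~\ref{prop:mix}, $\sigma^R$ is $I^+$-invariant and $I^-$-invariant for each ray $R\subset I$. The same follows for all $\sigma^J$ by induction. Indeed, let $R$ be a boundary ray of $J$ and let $J'$ be spanned by the other exponents of $J$. For almost all $v\in T_R$ and $w\in T_{J'}$, invariance of $\sigma^{J'}$ gives
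\[
\sigma_\phi^J(\tau(w))=\tau\circ\sigma_\phi^{J'}(w),\qquad\tau=\sigma^R_\phi(v).
\]
As $\tau$ maps $T_{J'}$ onto $v+T_{J'}$, this determines $\sigma^J_\phi$ from $\sigma_\phi^R$ and $\sigma^{J'}_\phi$.

Put $\sigma=\sigma^I_\phi$. The group $\U_I^I$ acts continuously on measurable maps by $(\tau\cdot\sigma)(\tau(v))=\tau\circ\sigma(v)$. Let $U$ be the stabilizer of $\sigma$, a closed subgroup. The transport of $\phi$ to $\phi^I(v)$ has the map $\sigma(v)^{-1}\cdot\sigma$. By invariance, $\sigma(v)\in U$ whenever $\phi^I(v)\in M_0$.

So the $U$-orbit of $0$ is conull, and the identity component of $U$ has an open orbit. Orbits of a connected unipotent group are closed, so this component is transitive. For almost every $v$ we have $\sigma(\tau(v))=\tau\circ\sigma(v)$ for almost every $\tau\in U$. Hence $\tau\mapsto\tau(v)$ is injective on a conull subset of $U$, and the stabilizer of $v$ is trivial. Thus $U$ is simply transitive and connected.
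\end{proof}

For $s\in U^-$ with $\phi^-(s(0))\in M_0$, we write $\phi\cdot s$ for the transport of $\phi$ to this point. Then $(\phi\cdot s)^-=\phi^-\circ s$. We define $\phi\cdot u$ for $u\in U^+$ in the same way.

\subsection{Smoothness of the Anosov splitting}
Let $\Pi$ be the projection onto $E^u$ along $E^s$. It is a continuous $\alpha$-invariant section of $\operatorname{End}(TM)$. The estimate in the next proof is of the kind used to bootstrap regularity in \cite{Has92}.

\begin{proposition}\label{prop:smooth}
The bundles $E^s$ and $E^u$ are $C^\infty$.
\end{proposition}
\begin{proof}
Let $\phi$ be a frame at $x\in M_0$. The linear part of $\phi^+\circ u$ at $0$ is a $C^r$ function of $u\in U^+$. For almost every $u$ it is the linear part of a regular frame, so it sends $T_-$ to $E^s$ and $T_+$ to $E^u$. By continuity this holds for all $u$. Hence $\Pi$ is $C^r$ along $W^u(x)$.

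Let $Q(x)<\infty$ be the $C^r$ norm of $\Pi$ on the unit ball of $W^u(x)$. Differentiate the identity $\Pi=Df^n\,(\Pi\circ f^{-n})\,Df^{-n}$ along the leaf. The $r$-th derivatives of $\Pi$ at time $-n$ appear with a factor at most
\[
C_r\|Df^n\|\,\|Df^{-n}\|\,\|Df^{-n}|_{E^u}\|^r.
\]
Since $r$ is large, this is less than $1/4$ for some fixed $n$. The other terms are linear in the lower derivatives of $\Pi$, and we interpolate them between the $C^r$ and $C^0$ norms. As $\Pi$ is bounded,
\[
Q(x)\le\tfrac12Q(f^{-n}x)+C .
\]
Iterating and using Poincar\'e recurrence, we get $Q\le2C$ almost everywhere. Unstable plaques vary continuously in the $C^\infty$ topology, so $\Pi$ is uniformly $C^{r-1}$ along all of them. This holds for every large $r$, and likewise along stable leaves. By Journ\'e's lemma \cite{Jou88}, $\Pi$ is $C^\infty$.
\end{proof}

\subsection{An invariant connection}
The foliations $W^s$, $W^u$ and their holonomies are now known to be smooth. We attach three objects to a frame $\phi$ over $M_0$. Each is unchanged by transport along $W^s$ and $W^u$.

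\begin{enumerate}[(a)]
\item For $v\in T_\pm$, let $X_v$ be the $q$-jet at $0$ of the vector field in $\operatorname{Lie}U^\pm$ with $X_v(0)=v$. The linear map $X:v\mapsto X_v$ is an equivariant function of $\phi$. For each $b$ and almost every base point, recurrence to a set where $\bar\phi$ and $X(\bar\phi)$ are bounded shows that $\theta_{nb}\cdot X$ has size $e^{o(n)}$ for infinitely many $n$. So, after shrinking $M_0$, the field $X_v$ has weight $\chi$ for $v\in T_\chi$.

\item Let $\Pi_\phi$ be the $q$-jet of $\phi^*\Pi$ at $0$. Since $\Pi_{b\phi}=\theta_b\cdot\Pi_\phi$ grows subexponentially, $\Pi_\phi$ has weight zero and $\Pi_{b\phi}=\Pi_\phi$. So asymptotic frames have the same $\Pi_\phi$.

\item Let $\omega_\phi$ be the value of the density $\omega$ of Lemma~\ref{lem:vol} on the image of a fixed basis of $T_+$. The ratio $\omega_{na_0\phi}/\omega_{na_0\psi}$ does not depend on $n$. If $\psi$ is a transport of $\phi$, this ratio tends to $1$ in one time direction, so $\omega_\psi=\omega_\phi$.
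\end{enumerate}

Fix $\phi$ at $x\in M_0$. In the rest of this subsection we regard $U^+$ as a group of diffeomorphisms of $T_+$. Let $\x$ be its Lie algebra of vector fields, and put
\[
Y_w=\Pi_\phi X_w|_{T_+}\quad(w\in T_-),\qquad\y=\{Y_w:w\in T_-\}.
\]
For $w\in T_\chi$, $Y_w$ is the $q$-jet of a vector field on $T_+$ which vanishes at $0$ and has weight $\chi$. Let $d$ be an integer larger than $2\max|\chi(a_0)|/\min|\chi(a_0)|$. Monomials on $T_+$ with weight in $\Sigma\cup I^+$ have degree at most $d$. We take $q>2d+1$ and regard $\x$ and $\y$ as spaces of polynomial vector fields of degree at most $d$.

When $\phi\cdot s$ is defined, put
\[
g_{\phi,s}=(\phi^+)^{-1}\circ\operatorname{hol}\circ(\phi\cdot s)^+,
\]
where $\operatorname{hol}$ is the stable holonomy to $W^u(x)$ that takes the base point of $\phi\cdot s$ to $x$. This is a $C^r$ local diffeomorphism of $T_+$ fixing $0$.

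\begin{lemma}\label{lem:jets}
The $q$-jet of $g_{\phi,s}$ at $0$ is $\gamma(s)$, where $\gamma$ is a homomorphism on $U^-$ with infinitesimal generators $Y_w$. The homomorphism $\gamma$ is unchanged by transport of $\phi$.
\end{lemma}
\begin{proof}
The $q$-jet of $(\phi\cdot s)^+$ at $0$ is the restriction to $T_+$ of the $q$-jet of $\phi^-\circ s$. The latter makes sense for every $s\in U^-$ and is $C^1$ in $s$. So the $q$-jet of $g_{\phi,s}$ extends to a $C^1$ function $\gamma_\phi$ on $U^-$, and $\gamma_\phi(st)=\gamma_\phi(s)\gamma_{\phi\cdot s}(t)$ for almost every $s$. Along $W^u(x)$, the derivative of the projection along stable leaves is $\Pi$. Hence the derivative of $\gamma_\phi$ at the identity sends $X_w$ to $Y_w$. By (a) and (b) the same holds for $\gamma_{\phi\cdot s}$. So $\gamma_\phi$ has constant logarithmic derivative, and the lemma follows.
\end{proof}

In particular $\y$ is a Lie algebra. Let $K_0$ be the group of diffeomorphisms of $T_+$ that commute with all $\theta_b$, normalize $\x$ and $\y$, and have determinant $\pm1$ at $0$. It is an algebraic group of polynomial maps of degree at most $d$. Let $\kk_0$ be its Lie algebra.

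We now compute the jets of $g=g_{\phi,s}$ away from $0$. For $u\in U^+$ with $u(0)$ in the domain of $g$, define $u'\in U^+$ by $u'(0)=g(u(0))$. For almost every such $u$, both $\phi\cdot s\cdot u$ and $\phi\cdot u'$ are defined, and they lie over the same stable leaf. Hence
\[
\phi\cdot s\cdot u=(\phi\cdot u'\cdot s')\kappa\qquad\text{for some }s'\in U^-,\ \kappa\in K.
\]
The frames $\phi\cdot s\cdot u$ and $\phi\cdot u'\cdot s'$ have the same objects (a)--(c), so $\kappa|_{T_+}\in K_0$. Comparing charts, we get the equality of germs at $0$
\begin{equation}\label{eq:hol}
u'^{-1}\circ g\circ u=g_{\phi\cdot u',s'}\circ\kappa|_{T_+}.
\end{equation}

\begin{lemma}\label{lem:nil}
The fields $Y_w$ generate an action $s\mapsto\hat g_s$ of $U^-$ on $T_+$ by polynomial maps, whose degree is bounded in terms of $\Sigma$ and $\dim M$.
\end{lemma}
\begin{proof}
We first show that $\mathfrak l=\x\oplus\kk_0\oplus\y$ is a Lie algebra. The set $\gamma(U^-)K_0$ is a closed group of $q$-jets with Lie algebra $\y\oplus\kk_0$. By \eqref{eq:hol} and continuity, it contains the jet of $u'^{-1}gu$ for all small $u$. Differentiate at $u=\id$. This shows that $\gamma(s)$ pushes $\x$ into $\mathfrak l$, up to order $q-1$, for almost every $s$ and hence for every $s$. Differentiating in $s$ gives $[\y,\x]\subset\mathfrak l$ up to order $q-1$. These brackets have degree at most $2d$, so the inclusion is exact.

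The flow $\theta_{ta_0}$ defines a diagonalizable derivation $\Delta$ of $\mathfrak l$. Its eigenvalues are positive on $\x$, zero on $\kk_0$ and negative on $\y$. Choose a $\Delta$-invariant Levi subalgebra $\mathfrak s$, and suppose that $\Delta\mathfrak s\ne0$. Take an eigenvector $X\in\mathfrak s\cap\x$. By the graded Jacobson--Morozov lemma it belongs to an $\mathfrak{sl}_2$-triple $(X,Z,Y)$ with $Z\in\kk_0$ and $Y\in\y$.

The space $\x$ is invariant under $\operatorname{ad}X$ and $\operatorname{ad}Z$. For $j>0$, the map $(\operatorname{ad}X)^j$ embeds the $(-j)$-eigenspace of $\operatorname{ad}Z$ in $\x$ into its $j$-eigenspace in $\x$. For $j=2$ the image misses $X$, because $Y\notin\x$. So $\operatorname{ad}Z$ has positive trace on $\x$. But evaluation at $0$ identifies $\x$ with $T_+$, so this trace is $-\operatorname{tr}DZ(0)$, which vanishes by the definition of $K_0$. This contradiction shows that $\Delta\mathfrak s=0$.

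A derivation maps the radical into the nilradical. Hence $\x$ and $\y$ generate a nilpotent algebra $\mathfrak g=\x\oplus\mathfrak g'$, where $\mathfrak g'=\mathfrak g\cap(\kk_0\oplus\y)$ consists of the fields vanishing at $0$. Let $G\supset G'$ be the corresponding simply connected groups. Since the decomposition is graded, multiplication $U^+\times G'\to G$ is polynomial with polynomial inverse. So $G$ acts on $G/G'\cong U^+$ by polynomial maps of degree bounded in terms of $\dim G$, hence in terms of $d$ and $\dim M$.

In exponential coordinates, the identification $U^+\cong T_+$ commutes with all $\theta_b$. So it and its inverse are polynomials of degree at most $d$. The generators of the resulting action on $T_+$ are the fields of $\mathfrak g$, because a polynomial field is determined by the values at $0$ of its iterated brackets with $\x$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:conn}
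The diffeomorphism $f$ preserves a $C^\infty$ linear connection.
\end{proposition}
\begin{proof}
Let $d_1$ bound the degrees of the maps $u'\hat g_{s'}\kappa u^{-1}$ with $u,u'\in U^+$, $s'\in U^-$ and $\kappa\in K_0$. By Lemma~\ref{lem:nil} it depends only on $\Sigma$ and $\dim M$, so we may assume $q>d_1$. By \eqref{eq:hol} and Lemma~\ref{lem:jets}, the derivatives of $g_{\phi,s}$ of order $d_1+1$ vanish almost everywhere, hence everywhere. So $g_{\phi,s}$ is a polynomial of degree at most $d_1$ with the same $q$-jet at $0$ as $\hat g_s$. Thus $g_{\phi,s}=\hat g_s$ on every connected neighborhood of $0$ where the holonomy is defined.

For $x\in M_0$, give $W^u(x)$ the flat connection $\nabla^u$ for which the linear frames $D(\phi^+\circ u)(0)|_{T_+}$, $u\in U^+$, are parallel. Its parallel translation between points of $M_0$ is the linear part of transport. So $\nabla^u$ is $f$-invariant and, almost everywhere, it does not depend on $r$ or $N$.

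Take a local product box around $x$, with smooth coordinates $(y,z)\in W^u_{\rm loc}(x)\times W^s_{\rm loc}(x)$. Write $z=\phi^-(s(0))$, so that $s=s(z)$ is a $C^r$ function of $z$. For almost every $z$, the chart $(\phi\cdot s)^+$ of the plaque through $z$, read in the coordinate $y$, is $\phi^+\circ\hat g_{s(z)}$. This expression and its inverse are defined and $C^r$ on the whole box, and the group $U^+$ is the same for all these plaques. So $\nabla^u$ agrees almost everywhere with a $C^{r-2}$ connection on $E^u$ along $W^u$. Such boxes cover $M$ and $r$ is arbitrary, so this connection is $C^\infty$.

Exchanging $f$ and $f^{-1}$ gives $\nabla^s$. With superscripts denoting components in $E^s\oplus E^u$, the required connection is
\[
\nabla_VW=\nabla^u_{V^u}W^u+\nabla^s_{V^s}W^s+[V^s,W^u]^u+[V^u,W^s]^s.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
By Propositions~\ref{prop:smooth} and~\ref{prop:conn} and Theorem~\ref{thm:BL}, $f$ is $C^\infty$ conjugate to a hyperbolic affine map of an infranilmanifold. A diffeomorphism commuting with this map lifts to the nilmanifold cover given by the maximal normal nilpotent subgroup of the fundamental group. There it commutes with a power of a lift of $f$, so it is affine by Walters' theorem \cite{Wal70}. Thus the conjugacy makes the whole centralizer of $f$ affine, and in particular $\alpha$. \qed

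\subsection{Proof of Theorem~\ref{B}}
Assume (ii). The previous proof makes the whole $\ZZ^k$-action affine. Suppose that it has a rank-one factor. Then some finite cover carries a continuous function which takes infinitely many values and is invariant under a lift of a nonzero element of the given $\ZZ^2$. The symmetric functions of its values on the fibers of the cover are continuous functions on $M$, invariant under that element. By mixing they are constant. So the function takes finitely many values, a contradiction.

Assume (i). A subgroup of finite index fixes a periodic point of an Anosov element, and lifts to an action by automorphisms of a nilmanifold without algebraic rank-one factors. By \cite[Section~2.5]{RHW14}, every rational plane in an open dense set of planes has the property that all its nonzero elements act ergodically. Choose such a plane containing a hyperbolic element. By \cite{GS15}, an action of $\ZZ^2$ by nilmanifold automorphisms whose nonzero elements are ergodic is exponentially mixing for Haar measure. This measure has maximal entropy, so projecting to $M$ gives (ii). \qed

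\section{Applying the main result to centralizers}\label{sec:app}
Every transitive Anosov diffeomorphism mixes exponentially for its measure of maximal entropy. Theorem~\ref{A} shows that, outside the affine case, this property is lost as soon as any commuting map is added, and that it is lost for typical observables.

\begin{corollary}
Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism which is not $C^\infty$ conjugate to an affine map of an infranilmanifold, and let $\mu$ be its measure of maximal entropy. Let $g$ be any $C^\infty$ diffeomorphism commuting with $f$. Then, for a residual set of pairs $(\varphi,\psi)$ of Lipschitz functions,
\[
\limsup_{|m|+|n|\to\infty}\frac1{|m|+|n|}\log\Bigl|\int\varphi\cdot\psi\circ f^mg^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Bigr|=0 .
\]
\end{corollary}
\begin{proof}
Let $F_j$ be the closed set of pairs whose correlations are at most $je^{-(|m|+|n|)/j}$ for all $m,n$. If some $F_j$ had interior, bilinearity would give \eqref{eq:EM}, contradicting Theorem~\ref{A}. So the complement of $\bigcup_jF_j$ is residual, and the formula holds there.
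\end{proof}

The corollary applies, for example, whenever two periodic orbits of $f$ have different Lyapunov exponents. It also applies to any transitive Anosov diffeomorphism of a manifold that is not diffeomorphic to an infranilmanifold.

\end{document}
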